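\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\tr{\operatorname{tr}}

\begin{document}
\title[Transparent connections and frame flows]{Transparent connections and frame flows on negatively curved four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a smooth closed negatively curved four-manifold. If the frame flow is not ergodic, a finite cover carries a flow-invariant unit normal field. We prove, with no pinching assumption, that if this field is fibrewise homotopic to a Hopf field, then the cover is K\"ahler. In particular, Brin's holonomy conjecture on ergodicity holds near every negatively curved K\"ahler surface. We deduce this from a rigidity theorem for connections with a parallel flag, which also shows that transparent connections on trivial bundles are gauge trivial, whether or not they are unitary. The rigidity theorem holds in all higher dimensions if the curvature is strongly negative.
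\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth, closed, connected, oriented manifold of dimension $n$ and negative sectional curvature. A {\it pair} on a complex vector bundle $E\to M$ consists of a linear connection $\nabla$ and an endomorphism $\Phi$, the Higgs field. Neither has to respect a Hermitian metric. A pair transports vectors along unit speed geodesics by the equation $\nabla_{\dot\gamma}s+\Phi s=0$, and it is {\it transparent} if every vector returns to itself along every closed geodesic. We study to what extent this transport determines the pair, and we apply the answer to the Levi-Civita connection of a four-manifold.

Paternain \cite{P} classified the transparent unitary connections for $n=2$ and found many non-trivial ones. In higher dimensions, Guillarmou, Paternain, Salo and Uhlmann \cite{GPSU} showed that a transparent unitary pair is trivial if it has no twisted conformal Killing tensors, and Paternain and Salo \cite{PS1} removed unitarity from this statement. Ceki\'c and Lefeuvre \cite{CL1,CL2} proved that the traces of the holonomies along closed geodesics determine a unitary connection in several cases, among them locally near a generic connection and globally in low rank.

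Let $\pi:SM\to M$ be the unit sphere bundle and $X$ the geodesic vector field. An {\it intertwiner} from $(E,\nabla,\Phi)$ to $(E^0,\nabla^0,\Phi^0)$ is a smooth isomorphism $u:\pi^*E\to\pi^*E^0$ which conjugates the two transports. In terms of the induced connection, this means
\begin{equation}\label{eq:transport}
\nabla_Xu+\Phi^0u-u\Phi=0.
\end{equation}
If $u(x,v)$ is independent of $v$, then (\ref{eq:transport}) says that $u$ is a gauge equivalence. We call $u$ {\it inessential} if its restriction to a great $3$-sphere in a fibre $S_xM$ is homotopic to a constant in $\operatorname{Iso}(E_x,E^0_x)$. By connectedness, the choice of sphere does not matter.

We call $\nabla^0$ {\it triangular} if $E^0$ has a complete flag of parallel subbundles. Unitary connections with abelian holonomy are triangular, and so are all connections with connected solvable holonomy group. The curvature is {\it strongly negative} if there is a $4$-form $\Psi$ such that $R+\Psi$ is negative definite on $\Lambda^2TM$, where $R$ is the curvature operator. By a theorem of Thorpe \cite{Th}, {\it every negatively curved four-manifold has strongly negative curvature}. So do the real, complex and quaternionic hyperbolic manifolds, by duality from \cite[Proposition 3.2]{BM}.

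\medskip

\noindent{\bf Theorem A}. {\it Suppose that $n\geq4$, that the curvature is strongly negative and that $\nabla^0$ is triangular. Then every inessential intertwiner from a pair $(E,\nabla,\Phi)$ to $(E^0,\nabla^0,\Phi^0)$ is a gauge equivalence. All intertwiners are inessential if $n\geq5$, or if $n=4$ and $E$ is isomorphic to $E^0$.}

\medskip

Under these assumptions on $M$, it follows that transparent pairs on $M\times\C^r$ are gauge trivial for every $r$, and that abelian unitary connections are determined by their holonomy traces (Corollary \ref{cor:transparent}). No smallness is assumed.

The topological hypothesis is needed when $n=4$. The pull-backs of $\Lambda^+$ and $\Lambda^-$ are both identified with the normal bundle $v^\perp$, and this gives an intertwiner which depends on $v$ \cite{CL2}. On a K\"ahler surface, $\Lambda^+\otimes\C$ is triangular.

Our second result concerns the frame flow, which moves an oriented orthonormal frame by parallel transport along the geodesic defined by its first vector. Brin \cite[Conjecture 2.9]{Br} conjectured that this flow is ergodic whenever the holonomy group is $SO(n)$. Brin and Gromov \cite{BG} proved ergodicity for odd $n\neq7$. For $n=4$, Ceki\'c, Lefeuvre, Moroianu and Semmelmann \cite{CLMS} proved it for pinching above $0.2928\ldots$, and Zhang and Zhang \cite{ZZ} have recently reached strict $1/4$-pinching in all dimensions. Pinching conditions of this kind exclude K\"ahler metrics, whereas the conjecture asks us to recognize them from the dynamics.

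If $n=4$ and the frame flow is not ergodic, then on a finite cover there is an {\it invariant normal field}: a smooth unit section $w$ of $\pi^*TM$ with $w(x,v)\perp v$ and $\nabla_Xw=0$ (see Subsection \ref{sub:near}). On each fibre, $w$ is a unit vector field tangent to $S^3$. A {\it Hopf field} is a vector field $v\mapsto J_0v$, where $J_0$ is an orthogonal complex structure of either orientation.

\medskip

\noindent{\bf Theorem B}. {\it Let $n=4$ and let $w$ be an invariant normal field whose restriction to one fibre is homotopic, through unit tangent fields, to a Hopf field. Then $w(x,v)=J_xv$ for a parallel orthogonal complex structure $J$. In particular, $g$ is K\"ahler.}

\medskip

As a consequence, the metrics which are K\"ahler on a finite cover form an open and closed subset of the negatively curved metrics with non-ergodic frame flow (Corollary \ref{cor:near}).

To prove Theorem A we restrict $u$ to great circles and regard the resulting loops as points of a Grassmannian. This is the Grassmannian model of a loop group \cite{PrS}, and the rescaling that we apply to it is modelled on the one used for harmonic maps in \cite{BuG}. On surfaces, loop groups were applied to non-unitary transport equations in \cite{PS2}. In this model the unknown pair disappears from the equations. A closed $2$-form on the frame bundle then takes the place of the Pestov identity. The rescaling removes the curvature of $\nabla^0$, and a topological argument removes $\Psi$. For another use of Thorpe's $4$-form in the Bochner technique, see \cite{Wi}.

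We do not settle Brin's conjecture in dimension four. The homotopy classes of unit vector fields on $S^3$ are indexed by $\Z$, and Theorem B treats the two classes which contain the K\"ahler examples. What remains is to show that no other class contains an invariant normal field. We also do not know whether negative sectional curvature suffices in Theorem A when $n\geq5$.

\section{Intertwiners and the Liv\v{s}ic theorem}

A section $f$ of a bundle pulled back to $SM$ has an expansion $f=\sum f_k$ in fibrewise spherical harmonics. Its {\it degree} is the largest $k$ with $f_k\neq0$, so finite degree means polynomial dependence on $v$. One has $\nabla_X=X_++X_-$, where $X_\pm$ changes the degree of a harmonic by $\pm1$. We shall use the following result.

\begin{Theorem}[{\cite[Theorem 1.4]{PS1}}]\label{thm:finite}
For any pair on a closed negatively curved manifold, every smooth solution of $\nabla_Xf+\Phi f=0$ has finite degree.
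\end{Theorem}

The theorem is stated in \cite{PS1} for trivial bundles, and the general case follows by adding a complementary bundle. In particular, an intertwiner and its inverse have finite degree.

Intertwiners are supplied by two versions of the Liv\v{s}ic theorem. We need them only for Corollary \ref{cor:transparent}.

\begin{Theorem}\label{thm:livsic}
{\rm (i)} A transparent pair on $M\times\C^r$ has an intertwiner to the trivial pair.

{\rm (ii)} If the holonomies of two unitary connections have equal traces along all primitive closed geodesics, there is an intertwiner between the connections.
\end{Theorem}

Part (i) is Kalinin's theorem \cite{Ka}, in its version for flows \cite{LZ}, together with the regularity theorem \cite[Theorem 2.4]{NT}. Part (ii) is \cite[Theorem 3.2]{CL1}.

We can already prove the last sentence of Theorem A.

\begin{Lemma}\label{lemma:inessential}
If $n\geq5$, or if $n=4$ and $E\cong E^0$, then every intertwiner is inessential.
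\end{Lemma}

\begin{proof}
For $n\geq5$, a great $3$-sphere is contractible in $S_xM$. Let $n=4$ and identify $E$ with $E^0$. Adding the identity of a complementary bundle turns $u$ into a map $SM\to GL(l,\C)$. Pull back the $3$-dimensional cohomology class which detects $\pi_3(GL(l,\C))$. By the Gysin sequence, its integral over a fibre is annihilated by $\chi(M)$. A negatively curved four-manifold has $\chi(M)>0$ \cite{Ch}, so the integral vanishes. The lemma follows because $\pi_3(GL(r,\C))\to\pi_3(GL(l,\C))$ is injective.
\end{proof}

\section{Setting up the Grassmannian model}

In this section and the next, $n\geq 4$, $\nabla^0$ is triangular and $u$ is an inessential intertwiner between bundles of rank $r$. We fix $d\geq1$ which bounds the degrees of $u$ and $u^{-1}$.

\subsection{The frame bundle}
Let $FM$ be the bundle of oriented orthonormal frames $p=(e_1,\dots,e_n)$. Let $X_a$ be the horizontal lift of $e_a$. Let $V_{ab}$ be the vertical field with $V_{ab}e_a=e_b$ and $V_{ab}e_b=-e_a$ which fixes the other vectors. All these fields preserve the natural measure on $FM$. We normalize $R$ so that $K_{ab}:=R(e_a,e_b,e_a,e_b)$ is the sectional curvature. Then
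\[[X_a,X_b]=\sum_{c<l}R(e_a,e_b,e_c,e_l)V_{cl},\qquad [V_{ab},X_c]=\delta_{ac}X_b-\delta_{bc}X_a.\]
From now on $j$ and $k$, when used as frame indices, run from $3$ to $n$. Set
\[\xi=e_1+ie_2,\qquad Z=X_1+iX_2,\qquad Y_j=V_{1j}+iV_{2j},\qquad V=V_{12}.\]
The structure equations give
\begin{equation}\label{eq:br1}
[\bar Y_j,Z]=2X_j,\qquad [X_j,\bar Y_j]=\bar Z,
\end{equation}
and, modulo $V$ and the fields $V_{jk}$,
\begin{equation}\label{eq:br2}
[Z,X_j]\equiv\frac12\sum_k\Big(R(\xi,e_j,\bar\xi,e_k)Y_k+R(\xi,e_j,\xi,e_k)\bar Y_k\Big).
\end{equation}
Let $\vartheta$ be the $1$-form dual to $V$ in the frame $\{X_a,V_{ab}\}$. The form $d\vartheta$ has $V$ and the $V_{jk}$ in its kernel. Since $[V_{1j},V_{2j}]=V$, we have
\begin{equation}\label{eq:dtheta}
d\vartheta(Z,\bar Z)=2iK_{12},\qquad d\vartheta(Y_k,\bar Y_j)=2i\delta_{jk}.
\end{equation}
Bundles and connections on $M$ are pulled back to $FM$ without change of notation.

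\subsection{The subbundle defined by an intertwiner}
For a frame $p$ at $x$, put
\[v(z)=\tfrac12(z^{-1}\xi+z\bar\xi),\qquad u_p(z)=u(x,v(z)).\]
Note that $v(e^{i\theta})=\cos\theta\,e_1+\sin\theta\,e_2$. Both $u_p$ and $u_p^{-1}$ are Laurent polynomials with exponents in $[-d,d]$, so
\[z^dE^0_x[z]\subset u_pE_x[z]\subset z^{-d}E^0_x[z].\]
We define
\[H=z^{-d}E^0[z]/z^dE^0[z],\qquad W_p=u_pE_x[z]/z^dE^0_x[z]\subset H_x,\]
and we let $H_+=E^0[z]/z^dE^0[z]$. Multiplication by $z$ and the operator $N=z\partial_z$ act on $H$.

\begin{Lemma}\label{lemma:W}
$W$ is a smooth subbundle of $H\to FM$ of rank $rd$, and it is real analytic along each fibre of $FM$. Its sections are preserved by $z$ and by the operators
\[\nabla^0_Z+z^2\nabla^0_{\bar Z}+2z\Phi^0,\qquad \nabla^0_{Y_j}-z^2\nabla^0_{\bar Y_j},\qquad \nabla^0_V-iN,\qquad\nabla^0_{V_{jk}}.\]
\end{Lemma}

\begin{proof}
The Laurent polynomial $\det u_p$ is invertible, so it is a monomial. Its winding number is zero because great circles are contractible, so it is constant. Multiplication by $u_p$ gives an isomorphism
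\begin{equation}\label{eq:coker}
E_x[z]\big/z^du_p^{-1}E_x^0[z]\cong W_p,
\end{equation}
and the left side has dimension $\deg\det(z^du_p^{-1})=rd$. Thus $W$ is the image of a bundle map $E[z]/z^{2d}E[z]\to H$ of constant rank. This map is smooth and polynomial in the frame, which proves the first assertion.

For $|z|=1$, the field $\frac12(z^{-1}Z+z\bar Z)$ is the horizontal lift of $v(z)$. Hence (\ref{eq:transport}) gives
\[(\nabla^0_Z+z^2\nabla^0_{\bar Z}+2z\Phi^0)(u_pf)=u_p(\nabla_Z+z^2\nabla_{\bar Z}+2z\Phi)f\]
for local sections $f$ of $E[z]$. The other operators are treated in the same way, using
\[Y_jv(z)=ze_j,\quad \bar Y_jv(z)=z^{-1}e_j,\quad Vv(z)=iz\partial_zv(z),\quad V_{jk}v(z)=0.\qedhere\]
\end{proof}

\subsection{Rescaling}
Choose a splitting $E^0=L_1\oplus\dots\oplus L_r$ into line bundles such that each $L_a\oplus\dots\oplus L_r$ is parallel, and choose Hermitian metrics on the $L_a$. We give $H$ the metric for which the lines $z^mL_a$, $-d\leq m<d$, are orthogonal and isometric to $L_a$. Then $N$ is Hermitian and $z$ has operator norm at most one.

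For $0<t<1$, let $h_t$ act on $z^mL_a$ as multiplication by $t^{rm+a}$. The weights $rm+a$ are distinct, and as $t\to0$,
\begin{equation}\label{eq:rescale}
h_tzh_t^{-1}=t^rz,\qquad h_t(z\Phi^0)h_t^{-1}=O(t),\qquad h_t\nabla^0h_t^{-1}=\nabla'+\alpha+O(t).
\end{equation}
Here $\nabla'$ is a direct sum of unitary connections on the $L_a$, $\alpha$ is a diagonal $1$-form on $M$, and the error terms are bounded uniformly on $M$. Let $P_t$ be the orthogonal projection onto $W_t:=h_tW$, let $P_+$ be the one onto $H_+$, and set
\[\varepsilon_t=\tr(P_+N)-\tr(P_tN).\]

\begin{Lemma}\label{lemma:limit}
As $t\to0$, $P_t$ converges at every frame to the projection $P_0$ onto a sum of lines $z^mL_a$. On each fibre of $FM$, $P_0$ is constant almost everywhere. The limit $\varepsilon_0$ of $\varepsilon_t$ is non-negative, and if $\varepsilon_0(p)=0$, then $u_p$ contains no negative powers of $z$.
\end{Lemma}

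\begin{proof}
Order the lines $z^mL_a$ by increasing weight and take a basis of $W_p$ in echelon form. After applying $h_t$ and normalizing, each basis vector converges to its first non-zero component. So $W_t$ converges to the sum $W_0$ of the pivot lines.

Among the index sets with non-zero Pl\"ucker coordinate, the set of pivots is the unique one of least total weight. By analyticity, on a fibre of $FM$ each Pl\"ucker coordinate vanishes either identically or on a null set. Hence $P_0$ is constant almost everywhere on the fibre.

Each $W_t$ is preserved by $z$, and therefore so is $W_0$. Thus $W_0$ is the sum of the $z^mL_a$ with $\lambda_a\leq m<d$, for some integers $\lambda_a\in[-d,d]$. Since $\dim W_0=rd$, we have $\sum\lambda_a=0$, and so
\[\varepsilon_0=\tfrac12\sum_a\lambda_a(\lambda_a-1)=\tfrac12\sum_a\lambda_a^2.\]
If this vanishes, all pivots lie in $H_+$. Every line with $m<0$ has smaller weight than every line in $H_+$, so $W_p\subset H_+$.
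\end{proof}

\section{Proof of Theorem A}

\subsection{A closed 2-form}
Consider the unitary connection $D=\nabla'-iN\vartheta$ on $H$. Fix $t$, write $P=P_t$, and let $B(U)=(1-P)(D_UP)P$ be the second fundamental form of $W_t$, extended complex linearly in $U$. Since $z$ preserves $W_t$, Lemma \ref{lemma:W} and (\ref{eq:rescale}) give $B(V)=B(V_{jk})=0$ and
\begin{align}
B(Y_j)&=t^{2r}(1-P)z^2B(\bar Y_j),\label{eq:BY}\\
B(Z)&=-t^{2r}(1-P)z^2B(\bar Z)+\rho_t,\label{eq:BZ}
\end{align}
where $\rho_t=-(1-P)\alpha(\xi)P+O(t)$. The terms $\rho_t$ are uniformly bounded. They tend to zero pointwise, because $P_0$ commutes with $\alpha$.

Let $F'$ be the curvature of $\nabla'$. The curvature of $D$ is $F'-iN\,d\vartheta$, so the curvature of the induced connection on $\det W_t$ is
\[\omega+\tr(PF')-i\tr(PN)\,d\vartheta.\]
Here, with $\langle A,A'\rangle=\tr(A'^*A)$,
\begin{equation}\label{eq:omega}
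\omega(U,U')=\tr\big(P[D_UP,D_{U'}P]\big)=\langle B(U'),B(\bar U)\rangle-\langle B(U),B(\bar U')\rangle.
\end{equation}
Since $\tr(P_+N)$ is constant, the form
\[\Theta:=\omega+\tr(PF')+i\varepsilon_t\,d\vartheta\]
is closed. It has $V$ and the $V_{jk}$ in its kernel, and (\ref{eq:dtheta}) gives
\begin{align}
\Theta(Z,\bar Z)&=\omega(Z,\bar Z)+\tr\big(PF'(\xi,\bar\xi)\big)-2\varepsilon_tK_{12},\label{eq:TZ}\\
\Theta(Y_k,\bar Y_j)&=\omega(Y_k,\bar Y_j)-2\varepsilon_t\delta_{jk}.\label{eq:TY}
\end{align}

The next lemma is the only place where we use that $u$ is inessential.

\begin{Lemma}\label{lemma:orbit}
Let $j\neq k$ and let $\mathcal O\subset FM$ be an orbit of the group $SO(4)$ which rotates $e_1,e_2,e_j,e_k$. Then
\[\int_{\mathcal O}\Theta(Y_k,\bar Y_j)=\int_{\mathcal O}\Theta(Y_j,\bar Y_j)=0.\]
\end{Lemma}

\begin{proof}
The vectors $e_1,e_2,e_j,e_k$ span a fixed subspace $Q\subset T_xM$. The quotient $G=\mathcal O/(SO(2)\times SO(2))$ is the Grassmannian of oriented planes in $Q$. If we regard Laurent polynomials as functions on the unit circle of the plane $e_1\wedge e_2$, then $H$, $H_+$, $W$ and $W_t$ descend to $G$. The sections of $H$ which descend are those annihilated by $D_V$ and $D_{V_{jk}}$, so $D$ descends too. On $G$, the form $\Theta$ is the curvature of $\det W_t\otimes(\det H_+)^{-1}$.

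Let $\mathcal H\to G$ be the bundle of Hardy spaces of these oriented circles. A continuous map $f$ from the unit sphere of $Q$ to $\operatorname{Iso}(E_x^0,E_x)$ defines a family of Fredholm Toeplitz operators
\[z^d\mathcal H\otimes E^0_x\longrightarrow\mathcal H\otimes E_x,\]
given by multiplication by $f$ followed by orthogonal projection. The index of this family in $K(G)$ depends only on the homotopy class of $f$. For $f=u^{-1}$ the operators are injective, and their cokernel is $W\cong W_t$ by (\ref{eq:coker}). For constant $f$ they are injective with cokernel isomorphic to $H_+$. Hence $c_1(W_t)=c_1(H_+)$, and $\Theta$ is exact on $G$.

The average of $\Theta$ under $SO(Q)$ is thus an exact invariant form on a compact symmetric space. Invariant forms on such a space are harmonic, so the average is zero. The lemma follows because $SO(Q)$ acts transitively on $\mathcal O$ and preserves $Y_j$ and $Y_k$.
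\end{proof}

We now obtain the integral identity on which the proof rests.

\begin{Proposition}\label{prop:identity}
Let $\Psi$ be a $4$-form on $M$ and set $\hat R_{jk}=(R+\Psi)(\xi,e_j,\bar\xi,e_k)$. Then
\[(n-2)\int_{FM}\Theta(Z,\bar Z)=\frac12\int_{FM}\sum_{j,k}\hat R_{jk}\,\Theta(Y_k,\bar Y_j).\]
\end{Proposition}

\begin{proof}
Integrate the equation $d\Theta(Z,X_j,\bar Y_j)=0$ over $FM$. The three fields preserve the measure, so only the bracket terms survive:
\[\int_{FM}\Theta([Z,X_j],\bar Y_j)+\Theta([X_j,\bar Y_j],Z)+\Theta([\bar Y_j,Z],X_j)=0.\]
By (\ref{eq:br1}) this reads $\int\Theta(Z,\bar Z)=\int\Theta([Z,X_j],\bar Y_j)$. Insert (\ref{eq:br2}) and sum over $j$. The terms $R(\xi,e_j,\xi,e_k)\Theta(\bar Y_k,\bar Y_j)$ cancel, since the first factor is symmetric in $j,k$ and the second is skew. This proves the identity for $\Psi=0$.

The function $\Psi(\xi,e_j,\bar\xi,e_k)$ vanishes for $j=k$. For $j\neq k$ it is a fixed multiple of $\Psi(e_1,e_2,e_j,e_k)$, so it is constant on the orbits of Lemma \ref{lemma:orbit}. By that lemma, $\Psi$ contributes nothing to the integral.
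\end{proof}

\subsection{The limit $t\to0$}
Choose $\Psi$ so that $R+\Psi$ is negative definite. The condition is open and convex, so we may take $\Psi$ smooth. Substituting (\ref{eq:TZ}) and (\ref{eq:TY}) in Proposition \ref{prop:identity}, we get
\begin{multline}\label{eq:main}
\int_{FM}\Big((n-2)\,\omega(Z,\bar Z)-\frac12\sum_{j,k}\hat R_{jk}\,\omega(Y_k,\bar Y_j)\Big)\\
=\int_{FM}\Big(\varepsilon_t\sum_j(2K_{12}-K_{1j}-K_{2j})-(n-2)\tr\big(P_tF'(\xi,\bar\xi)\big)\Big).
\end{multline}
The right side tends to zero with $t$. Indeed, its integrand is bounded, and on each fibre $\varepsilon_0$ and $P_0$ are constant almost everywhere, while $2K_{12}-K_{1j}-K_{2j}$ and $F'(\xi,\bar\xi)$ have mean zero.

We estimate the left side for small $t$. By (\ref{eq:BZ}) and (\ref{eq:omega}),
\[\omega(Z,\bar Z)=|B(\bar Z)|^2-|B(Z)|^2\geq(1-2t^{4r})|B(\bar Z)|^2-2|\rho_t|^2\geq-2|\rho_t|^2,\]
and $\int|\rho_t|^2\to0$ by dominated convergence. Next, put $b_t^2=\sum_j|B(\bar Y_j)|^2$. By (\ref{eq:BY}) and (\ref{eq:omega}),
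\[\omega(Y_k,\bar Y_j)=\langle B(\bar Y_j),B(\bar Y_k)\rangle+O(t^{4r}b_t^2).\]
There is $c>0$ such that, for every complex vector $\eta=\sum\eta_je_j$,
\[\sum_{j,k}\hat R_{jk}\,\eta_j\bar\eta_k=(R+\Psi)(\xi\wedge\eta,\overline{\xi\wedge\eta})\leq-c|\eta|^2.\]
Applying this to each matrix entry of the $B(\bar Y_j)$, we find for small $t$ that
\[-\sum_{j,k}\hat R_{jk}\,\omega(Y_k,\bar Y_j)\geq \frac c2\,b_t^2.\]
Hence (\ref{eq:main}) forces $\int b_t^2\to0$.

By (\ref{eq:TY}) and Lemma \ref{lemma:orbit},
\[2\int_{FM}\varepsilon_t=\int_{FM}\omega(Y_3,\bar Y_3)\leq\int_{FM} b_t^2,\]
so $\int\varepsilon_0\leq0$. Lemma \ref{lemma:limit} now shows that $u_p$ has no negative powers of $z$ for almost every $p$, and by continuity for every $p$. Changing the signs of $e_2$ and $e_3$ replaces $z$ by $z^{-1}$, so $u_p$ has no positive powers either. Thus $u$ is constant on every great circle, and therefore independent of $v$. Together with Lemma \ref{lemma:inessential}, this proves Theorem A.\qed

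\medskip

Combining Theorem A with Theorem \ref{thm:livsic} gives the following.

\begin{Corollary}\label{cor:transparent}
Suppose that $n=4$, or that $n\geq5$ and the curvature is strongly negative.

{\rm (i)} Every transparent pair on $M\times\C^r$ has $\Phi=0$ and a gauge trivial connection.

{\rm (ii)} Let $\nabla^0$ and $\nabla$ be unitary connections on the same bundle whose holonomies have equal traces along all primitive closed geodesics. If $\nabla^0$ has abelian holonomy, then the two connections are gauge equivalent.
\end{Corollary}

\section{Invariant line bundles}

In Theorem B no second connection is given, so we have to construct one. The difficulty lies at the points of $M$ where the degree in $v$ drops. The next lemma allows us to cross them.

\begin{Lemma}\label{lemma:removable}
Let $n\geq3$ and let $f$ be a spherical harmonic of degree $k$ with values in a bundle with connection.

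{\rm (i)} If $f$ is smooth on $M$, $f\neq0$ and $X_+f=0$, then the set $\{x:f(x,\cdot)=0\}$ has $(n-1)$-dimensional Hausdorff measure zero.

{\rm (ii)} Let $O\subset M$ be open and let $\Sigma$ be a closed set of $(n-1)$-dimensional measure zero. If $f$ is bounded and smooth over $O\setminus\Sigma$ and $X_+f$ extends smoothly over $O$, then so does $f$.
\end{Lemma}

\begin{proof}
Identify harmonics with homogeneous elements of the ring $\C[v]/(v\cdot v)$, which is a domain. The symbol of $X_+$ at $\zeta$ is multiplication by $\zeta\cdot v$, so it is injective for every non-zero {\it complex} covector $\zeta$. Hence $X_+$ is elliptic. By the Nullstellensatz it is also of finite type: the derivatives of some fixed order of a solution are smooth linear combinations of the lower ones. A finite jet of a solution then satisfies a linear ODE along every curve, so a non-zero solution has no zero of infinite order.

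For (i), let $x$ be a zero of order $l\geq1$. Consider the differentials at $x$ of all real components of the derivatives of $f$ of order $l-1$. If they were multiples of a single covector $\zeta$, the leading Taylor term of $f$ would be $(\zeta\cdot y)^lc$ with $c\neq0$. The equation would then give $(\zeta\cdot v)c=0$, which is impossible. So two of these differentials are independent, and near $x$ the zeros of order $l$ lie in a submanifold of codimension two. Countably many such submanifolds cover the zero set.

For (ii), cover a compact part of $\Sigma$ by finitely many balls whose radii $r_i$ have $\sum r_i^{n-1}$ arbitrarily small. This gives cut-off functions $\chi$ which vanish near that part, with $1-\chi$ and $d\chi$ arbitrarily small in $L^1$. Since $f$ is bounded, the distribution $X_+f$ equals its smooth extension on $O$. Elliptic regularity finishes the proof.
\end{proof}

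Polynomial factorizations of invariant projectors, as in the first step below, are also used in \cite{ZZ}.

\begin{Proposition}\label{prop:line}
Let $n\geq4$, let $\nabla$ be a unitary connection on $E$, and let $\mathcal L\subset\pi^*E$ be a smooth line subbundle preserved by $\nabla_X$. Then there are a line bundle $L\to M$, a pair on $L$, and a smooth unitary isomorphism $\pi^*L\to\mathcal L$ which conjugates the transport of the pair to that of $\nabla$.
\end{Proposition}

\begin{proof}
The orthogonal projection $\Pi$ onto $\mathcal L$ satisfies $\nabla_X\Pi=0$, so it has finite degree by Theorem \ref{thm:finite}.

We first work on one fibre. The polynomial functions on $S_xM$ form the ring $\mathcal A=\C[v]/(v\cdot v-1)$. This is the coordinate ring of the complement of an irreducible hyperplane section in a smooth projective quadric of dimension at least three. The section generates the Picard group of the quadric, so $\mathcal A$ has trivial Picard group and only constant units. The degree is additive on $\mathcal A$, because $\C[v]/(v\cdot v)$ is a domain.

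The matrix $\Pi_x$ is an idempotent of rank one over $\mathcal A$. Its image is therefore free, and $\Pi_x=s\tau$ for a polynomial vector $s$ and a polynomial covector $\tau$ with $\tau s=1$. Since $\Pi_x$ is an orthogonal projection, $|s|^2|\tau|^2=1$. So $|s|^2$ is a unit, and we may assume $|s|=1$. Then $\Pi_x=ss^*$ and $\deg\Pi_x=2\deg s$. Every polynomial section of $\mathcal L$ over $S_xM$ is $fs$ with $f\in\mathcal A$. In particular, a polynomial section of unit length is unique up to a constant phase.

Let $2m$ be the degree of $\Pi$ and let $\Sigma$ be the zero set of $\Pi_{2m}$. Since $X_+\Pi_{2m}=0$, Lemma \ref{lemma:removable}(i) applies to $\Sigma$. Over $M\setminus\Sigma$, the fibrewise sections of $\mathcal L$ of degree at most $m$ form the one-dimensional kernel of a smooth bundle map. So there $s$ can locally be chosen to depend smoothly on $x$.

Now let $O\subset M$ be any small ball. Over $O\times S^{n-1}$ the bundle $\mathcal L$ has a smooth unit section $\sigma$. Write $\beta_\sigma=-i\langle d^v\sigma,\sigma\rangle$, where $d^v$ is the differential along the spheres. We solve a Poisson equation on each sphere and change the phase of $\sigma$ accordingly, so that $\beta_\sigma$ becomes coclosed. For $x\in O\setminus\Sigma$ write $s=e^{i\varphi}\sigma$, with the phase of $s$ fixed so that $\varphi$ has mean zero. Then $d^v\varphi=\beta_s-\beta_\sigma$, and with $\Delta=(d^v)^*d^v$,
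\[\Delta\varphi=(d^v)^*\beta_s=\operatorname{Im}\langle\Delta s,s\rangle.\]
The right side has degree at most $2m$. It is bounded independently of $x$, since $|s|=1$ and $\deg s=m$. Hence $\varphi$ is smooth and bounded over $O\setminus\Sigma$, and it has degree at most $2m$.

By invariance of $\mathcal L$ we have $\nabla_X\sigma=b\sigma$, with $b$ smooth over $O$. Over $O\setminus\Sigma$ we also have $\nabla_Xs=as$, where $\deg a\leq1$ because $\deg\nabla_Xs\leq m+1$. Thus $iX\varphi=a-b$, and for $k\geq1$,
\[X_+\varphi_k=ib_{k+1}-X_-\varphi_{k+2}.\]
By Lemma \ref{lemma:removable}(ii) and descending induction on $k$, the function $\varphi$ extends smoothly over $O$. So $s$ extends smoothly. By continuity it still has unit length and degree at most $m$, and still $\nabla_Xs=as$ with $\deg a\leq1$.

Two such local sections differ by a function on the base, so they span a Hermitian line bundle $L\to M$. Evaluation at $v$ is a unitary isomorphism $\pi^*L\to\mathcal L$. For a function $f$ on $O$,
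\[\nabla_X(fs)=\big(df(v)+a_1f\big)s+a_0fs.\]
The first term defines a connection on $L$, and the second defines a Higgs field.
\end{proof}

\begin{Theorem}\label{thm:split}
Suppose that $n\geq4$ and that the curvature is strongly negative. Let $\nabla$ be a unitary connection on $E$ and let $\pi^*E=\mathcal L_1\oplus\dots\oplus\mathcal L_r$ be a smooth orthogonal splitting into lines preserved by $\nabla_X$. If $n=4$, assume that the induced map from a fibre $S_xM$ to the flag manifold of $E_x$ is null-homotopic. Then each $\mathcal L_a$ is the pull-back of a parallel subbundle of $E$.
\end{Theorem}

\begin{proof}
Proposition \ref{prop:line} gives an intertwiner $u$ from $(E,\nabla,0)$ to a direct sum of pairs on line bundles $L_a$, with $u\mathcal L_a=\pi^*L_a$. On a fibre, $u^{-1}$ is a lift to $U(r)$ of the map to the flag manifold $U(r)/U(1)^r$. The projection is injective on $\pi_3$, so $u$ is inessential. By Theorem A, $u$ is a gauge equivalence.
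\end{proof}

\section{Proof of Theorem B}

\subsection{The complex structure}
Suppose that $w(x_0,\cdot)$ is homotopic to $v\mapsto J_0v$. We orient $M$ so that $J_0\in\Lambda^+$, where $2$-forms are identified with skew endomorphisms. The complex structures in $\Lambda^+_x$ form a $2$-sphere. For each unit vector $v$, the map $J\mapsto Jv$ is a diffeomorphism from this sphere onto the unit sphere of $v^\perp$. Hence $w(x,v)=J(x,v)v$ for a unique smooth section $J$ of $\pi^*\Lambda^+$. Moreover $\nabla_XJ=0$, and the map $J(x_0,\cdot):S^3\to S^2$ is null-homotopic.

The three eigenlines of $[J,\cdot\,]$ give an invariant orthogonal splitting of $\pi^*\Lambda^+\otimes\C$. On the fibre over $x_0$, the associated map to the flag manifold factors through $J(x_0,\cdot)$, so it is null-homotopic. By Thorpe's theorem, Theorem \ref{thm:split} applies. It shows that the line $\C J(x,v)$ does not depend on $v$. This line contains only two complex structures and the fibres are connected, so $J$ does not depend on $v$. Now $\nabla_XJ=0$ says that $J$ is parallel.\qed

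\subsection{Metrics near a K\"ahler metric}\label{sub:near}
Let $n=4$ and regard $FM$ as a principal $SO(3)$-bundle over $SM$. If the frame flow is not ergodic, it preserves a smooth principal subbundle whose structure group is a proper closed subgroup of $SO(3)$. This is Brin's transitivity group; see \cite[Section 3]{CLMS}.

Every proper closed subgroup of $SO(3)$ has an orbit in $S^2$ with at most $12$ points. Such an orbit defines a flow-invariant covering of $SM$ inside the unit sphere bundle of $v^\perp$. Since $\pi_1(SM)=\pi_1(M)$, we obtain an invariant normal field on a cover of $M$ of degree at most $12$. There are finitely many such covers. Fix a finite cover $\hat M$ which dominates all of them. Then every negatively curved metric on $M$ with non-ergodic frame flow has an invariant normal field on $\hat M$.

We also need the theorem of Brin and Gromov \cite{BG} that the unitary frame flow of a closed negatively curved K\"ahler surface is ergodic. It implies that on such a surface every invariant measurable section of $\{v,Jv\}^\perp$ vanishes. Hence the only invariant normal fields, even among measurable ones, are $\pm Jv$.

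\begin{Corollary}\label{cor:near}
Let $\mathcal N$ be the set of smooth negatively curved metrics with non-ergodic frame flow on a closed oriented four-manifold $M$, with the $C^2$ topology. The metrics which are K\"ahler on a finite cover form an open and closed subset of $\mathcal N$. In particular, every negatively curved K\"ahler metric on $M$ has a $C^2$ neighbourhood in which all metrics with holonomy $SO(4)$ have ergodic frame flow.
\end{Corollary}

\begin{proof}
Suppose that $g\in\mathcal N$ is K\"ahler on some finite cover. On a common cover, its invariant normal field from $\hat M$ equals $\pm Jv$. So $J$ descends to $\hat M$, and we may work on $\hat M$ throughout.

Let $g_i\to g$ in $\mathcal N$. If the $g_i$ have parallel orthogonal complex structures, a subsequence of these converges in $C^1$ to such a structure for $g$. This proves closedness.

Suppose now that $g$ is K\"ahler, and let $w^i$ be an invariant normal field for $g_i$. We identify the sphere bundles by the positive self-adjoint isometries between $g_i$ and $g$, which tend to the identity in $C^2$. For a section $f$ of $\pi^*T\hat M$, let
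\[\mathcal C(f)=\langle R\nabla^vf,\nabla^vf\rangle+\langle\mathcal Ff,\nabla^vf\rangle\]
be the curvature term in the Pestov identity of $g_i$. Here $R$ acts as the Jacobi operator and $\mathcal F$ is the curvature of $T\hat M$ contracted with $v$. There are $\kappa,C>0$, independent of $i$, such that
\[\mathcal C(f)\leq-\kappa\|\nabla^vf\|^2+C\|f\|\,\|\nabla^vf\|.\]
By \cite[Section 3]{GPSU}, we have $\mathcal C(f)=\|\nabla^hf\|^2$ if $\nabla_Xf=0$, and $\mathcal C(f)\geq0$ if $f$ is a spherical harmonic with $X_+f=0$.

The second fact, applied to the top component of $w^i$, bounds the degree of $w^i$ independently of $i$. Thus the $w^i$ are sections of a fixed finite-rank bundle of polynomials over $\hat M$, and the first fact bounds them in $H^1$. A subsequence converges weakly in $H^1$ and almost everywhere on $\hat M$. The limit is a measurable invariant normal field for $g$, so it is $\pm Jv$.

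On almost every fibre the convergence is uniform, because the degrees are bounded. So, far enough along the subsequence, $w^i$ is homotopic on such a fibre to a Hopf field, and $g_i$ is K\"ahler by Theorem B. The argument applies to any subsequence of $(g_i)$, and openness follows.
\end{proof}

\begin{thebibliography}{CLMS}

\bibitem[BM]{BM} R.G. Bettiol, R.A.E. Mendes, {\it Strongly positive curvature}, arXiv:1403.2117.

\bibitem[Br]{Br} M. Brin, {\it Ergodic theory of frame flows}, in Ergodic Theory and Dynamical Systems II, Progr. Math. {\bf 21}, Birkh\"auser, 1982, 163--183.

\bibitem[BG]{BG} M. Brin, M. Gromov, {\it On the ergodicity of frame flows}, Invent. Math. {\bf 60} (1980), 1--7.

\bibitem[BuG]{BuG} F.E. Burstall, M.A. Guest, {\it Harmonic two-spheres in compact symmetric spaces, revisited}, Math. Ann. {\bf 309} (1997), 541--572.

\bibitem[CL1]{CL1} M. Ceki\'c, T. Lefeuvre, {\it The holonomy inverse problem}, arXiv:2105.06376.

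\bibitem[CL2]{CL2} M. Ceki\'c, T. Lefeuvre, {\it Isospectral connections, ergodicity of frame flows, and polynomial maps between spheres}, arXiv:2209.11109.

\bibitem[CLMS]{CLMS} M. Ceki\'c, T. Lefeuvre, A. Moroianu, U. Semmelmann, {\it On the ergodicity of the frame flow on even-dimensional manifolds}, arXiv:2111.14811.

\bibitem[Ch]{Ch} S.-S. Chern, {\it On curvature and characteristic classes of a Riemann manifold}, Abh. Math. Sem. Univ. Hamburg {\bf 20} (1955), 117--126.

\bibitem[GPSU]{GPSU} C. Guillarmou, G.P. Paternain, M. Salo, G. Uhlmann, {\it The X-ray transform for connections in negative curvature}, Comm. Math. Phys. {\bf 343} (2016), 83--127.

\bibitem[Ka]{Ka} B. Kalinin, {\it Liv\v{s}ic theorem for matrix cocycles}, Ann. of Math. {\bf 173} (2011), 1025--1042.

\bibitem[LZ]{LZ} Z. Lian, J. Zhang, {\it Liv\v{s}ic theorem for matrix cocycles over an Axiom A flow}, Commun. Math. Stat. {\bf 10} (2022).

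\bibitem[NT]{NT} V. Ni\c{t}ic\u{a}, A. T\"or\"ok, {\it Regularity of the transfer map for cohomologous cocycles}, Ergodic Theory Dynam. Systems {\bf 18} (1998), 1187--1209.

\bibitem[P]{P} G.P. Paternain, {\it Transparent connections over negatively curved surfaces}, arXiv:0809.4360.

\bibitem[PS1]{PS1} G.P. Paternain, M. Salo, {\it Carleman estimates for geodesic X-ray transforms}, arXiv:1805.02163.

\bibitem[PS2]{PS2} G.P. Paternain, M. Salo, {\it The non-Abelian X-ray transform on surfaces}, arXiv:2006.02257.

\bibitem[PrS]{PrS} A. Pressley, G. Segal, {\it Loop Groups}, Oxford University Press, 1986.

\bibitem[Th]{Th} J.A. Thorpe, {\it On the curvature tensor of a positively curved $4$-manifold}, Proc. Thirteenth Biennial Seminar of the Canadian Mathematical Congress, Vol. 2, 1972, 156--159.

\bibitem[Wi]{Wi} M. Wink, {\it A Thorpe trick for the Bochner technique}, arXiv:2609.11653.

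\bibitem[ZZ]{ZZ} H. Zhang, S. Zhang, {\it Pinching and tensorial rigidity for ergodicity of frame flows}, arXiv:2608.09600.

\end{thebibliography}

\end{document}
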